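\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Triple products in simple groups]{Triple products in simple groups and Lagarias' theorem without discreteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By a theorem of Lagarias, a relatively dense subset of $\mathbb{R}^n$ with uniformly discrete difference set is a Meyer set. Machado extended this to amenable groups and, assuming that two difference sets are uniformly discrete, to simple groups of higher rank.

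We show that in simple groups, of any rank, no discreteness assumption is needed. Let $G$ be a non-compact simple algebraic group over a local field of characteristic $0$, and let $Y$ be an ergodic left-invariant random closed subset of $G$. Then either $YY^{-1}Y$ is dense in $G$, or $Y$ is covered by finitely many translates of an approximate lattice. An arithmetic example shows that three factors cannot be replaced by two. We deduce a dichotomy for the return times of an arbitrary Borel set in a probability measure preserving action of $G$. The proof studies the product of two independent copies of $Y$, by means of unipotent shearing and a count of close pairs of points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Following \cite{BH,Hru}, we say that a subset $\Lambda$ of a locally compact group $G$ is an \emph{approximate lattice} when it has three properties:
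\begin{itemize}
\item (approximate subgroup) $\Lambda$ is symmetric, contains $e$, and $\Lambda^2\subset F\Lambda$ for a finite set $F$;
\item (uniformly discrete) $e$ is an isolated point of $\Lambda^{-1}\Lambda$;
\item (finite co-volume) $\Lambda\mathcal{F}=G$ for a Borel set $\mathcal{F}$ of finite Haar measure.
\end{itemize}

In Euclidean spaces these sets were classified by Meyer \cite{Mey}, and they are the standard models of quasi-crystals. Their structure in semi-simple groups is now understood as well \cite{Hru,Mac2,Mac3}: an approximate lattice of a simple algebraic group in characteristic $0$ is commensurable with a lattice or with an arithmetic model set. It is therefore natural to ask how little one has to know about a set in order to find an approximate lattice behind it.

The first answer is due to Lagarias \cite{Lag}. A relatively dense set $X\subset\mathbb{R}^n$ is a Meyer set as soon as $X-X$ is uniformly discrete. Konieczny \cite{Kon} made this quantitative using additive combinatorics. Machado \cite{Mac1} proved it for unimodular amenable groups. He also treated simple groups of rank at least $2$, using superrigidity, when both $X^{-1}X$ and $XX^{-1}$ are uniformly discrete and the hull of $X$ carries an invariant probability measure. All these theorems start from the assumption that a difference set is discrete. Our purpose is to show that in a simple group it is enough for a product set to miss one open set.

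In this article, a \emph{simple group} is a group $G=\mathbb{G}(k)^+$, where $k$ is a local field of characteristic $0$, $\mathbb{G}$ is a connected almost $k$-simple algebraic group of $k$-rank at least $1$, and $\mathbb{G}(k)^+$ is the finite index subgroup of $\mathbb{G}(k)$ generated by unipotent elements. Examples are $\SL_n(\mathbb{R})$, $\SL_n(\mathbb{Q}_p)$ and $\SO(n,1)^\circ$ for $n\geq2$. An \emph{invariant random set} is a random non-empty closed subset of $G$ whose law is invariant under left translations.

\begin{theorem}\label{Theorem: main}
Let $G$ be a simple group and let $Y$ be an ergodic invariant random set, with law $\nu$. Then at least one of the following holds:
\begin{enumerate}
\item $YY^{-1}Y$ is almost surely dense in $G$;
\item there are an approximate lattice $\Lambda$, almost surely contained in $Y^{-1}Y$, and an integer $n$ such that every element of $\supp\nu$ is covered by $n$ left translates of $\Lambda$.
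\end{enumerate}
\end{theorem}

The set $Y$ is not assumed to be discrete, or even countable. If $Y$ is a random coset of a closed subgroup of finite co-volume, the theorem says that the subgroup is discrete or equal to $G$, which is a form of Borel's density theorem \cite{Bor}. One may also compare it with the fact that a large subset $A$ of a finite simple group satisfies $A^3=G$ \cite{Gow,NP}.

Nothing of the kind is true in $\mathbb{R}$. Move the points of a random translate of $\mathbb{Z}$ by independent uniform amounts in $[0,1/10]$. The resulting set $Y$ is not covered by finitely many translates of a Meyer set, although $Y-Y+Y$ is not dense.

For a single closed set $X$, let $\Omega_X$ be its \emph{invariant hull}, the closure of $\{gX:g\in G\}$ in the Chabauty topology. A measure on $\Omega_X$ is \emph{proper} if it does not charge the empty set.

\begin{theorem}\label{Theorem: hull}
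Let $G$ be a simple group. Let $X\subset G$ be a closed subset such that:
\begin{enumerate}
\item $(X^{-1}X)^2$ is not dense in $G$;
\item $\Omega_X$ carries a proper ergodic $G$-invariant probability measure $\nu$.
\end{enumerate}
Then conclusion (2) of Theorem \ref{Theorem: main} holds. In particular, if $X\in\supp\nu$, then $X\subset F\Lambda$ with $F$ finite and $\Lambda$ an approximate lattice. If in addition $X^{-1}X$ is locally finite, then $X^{-1}X$ is itself an approximate lattice.
\end{theorem}

The condition $X\in\supp\nu$ is automatic when the hull is minimal. Lagarias' hypothesis says that $(X^{-1}X)^2$ misses a punctured neighbourhood of the identity. In Theorem \ref{Theorem: hull} any non-empty open set will do. There is moreover no hypothesis on $XX^{-1}$ or on the rank. See Remark \ref{Remark: comparison} for the comparison with \cite[Thm.~1.3]{Mac1}.

Both results come from a statement about two independent sets. The \emph{intensity} of an invariant random set is its expected number of points per unit of Haar measure.

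\begin{theorem}\label{Theorem: two sets}
Let $G$ be a simple group and let $Y,Y'$ be independent ergodic invariant random sets. Then either $YY'^{-1}Y'$ is almost surely dense in $G$, or $YY'^{-1}$ has finite intensity.
\end{theorem}

Take for $Y$ and $Y'$ random cosets of two lattices $\Gamma_1$ and $\Gamma_2$. We find that $\Gamma_1\Gamma_2$ is dense unless the lattices are commensurable, a well-known consequence of Ratner's theorems \cite{Rat2,Rat3}. Theorem \ref{Theorem: two sets} shows that this phenomenon needs neither a subgroup nor a homogeneous space.

Finally, the number of factors in Theorem \ref{Theorem: main} is optimal, even for very regular sets.

\begin{proposition}\label{Proposition: example}
There is a uniformly discrete and relatively dense set $X\subset\SL_2(\mathbb{R})$, whose hull is minimal and carries an invariant probability measure, such that:
\begin{enumerate}
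\item for all $Y\in\Omega_X$, the elements of $Y^{-1}Y$ and of $YY^{-1}$ have integer trace, so that both sets are nowhere dense;
\item no $Y\in\Omega_X$ is covered by finitely many left translates of an approximate lattice.
\end{enumerate}
\end{proposition}

\subsection{Return times and two questions}
Let $G$ act on a standard probability space $(Z,\zeta)$ preserving the measure. For $B\subset Z$ and $z\in Z$, the sets of \emph{return times} and of \emph{hitting times} are
$$\mathcal{R}(B):=\{g\in G: gB\cap B\neq\emptyset\},\qquad T(z,B):=\{g\in G:gz\in B\}.$$
For amenable $G$, Machado \cite[\S1.1]{Mac1} showed that the hitting times of a cross-section with uniformly discrete return times are covered by finitely many translates of an approximate lattice. He asked for an extension to simple Lie groups. We obtain it in a much stronger form, where $B$ need not be a cross-section.

\begin{theorem}\label{Theorem: return times}
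Let a simple group $G$ act ergodically on $(Z,\zeta)$, and let $B\subset Z$ be a Borel set that meets almost every orbit. Then either $\mathcal{R}(B)^2$ is dense in $G$, or there is an approximate lattice $\Lambda$ such that $T(z,B)$ is covered by finitely many right translates of $\Lambda$ for almost every $z$.
\end{theorem}

The example of Proposition \ref{Proposition: example} says nothing about the product of two \emph{independent} sets, and we do not know whether the third factor in Theorem \ref{Theorem: two sets} is needed.

\begin{question}
In the setting of Theorem \ref{Theorem: two sets}, is $YY'^{-1}$ either dense or locally finite?
\end{question}

The invariant measure in Theorem \ref{Theorem: hull} cannot be replaced by relative density, as a minimal parabolic subgroup shows. In particular we do not address \cite[Question 1]{Mac1}, where no measure is given. The following would be a natural substitute.

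\begin{question}
Let $X$ be a closed relatively dense subset of a simple group, with minimal hull. Suppose that $X$ is not covered by finitely many translates of an approximate lattice. Does the closure of $(X^{-1}X)^2$ contain a non-trivial one-parameter unipotent subgroup?
\end{question}

\subsection{Outline of the proof}
The central object is the closure $C$ of $YY'^{-1}$. Since $Y$ and $Y'$ are independent, the law of $C$ is invariant under left \emph{and} right translations, hence under conjugation. Suppose that $CY'$ is not dense.

In Section \ref{Section: dimension} we show that $C$ has dimension zero. If $C$ had many points at comparable tiny distances from each other, conjugation by a unipotent flow would pull them far apart, all at the same time. The corresponding translates of $Y'$ would then be nearly independent, and would fill the holes of $CY'$. This is the shearing argument of Ratner \cite{Rat1}.

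Shearing cannot exclude that $C$ splits in two at a very sparse sequence of scales. We do this in Section \ref{Section: pairs}, which contains the main new idea. A random conjugation almost always expands a given small element, and so does its inverse. By invariance, a close pair of points of $C$ must therefore be accompanied, on average, by polynomially many more distant pairs. A set of dimension zero does not have enough pairs, so close pairs are rare and $C$ has finite intensity. The argument can be seen as a quantitative relative of Furstenberg's proof of Borel's theorem \cite{Fur}.

In Section \ref{Section: structure} we pass from finite intensity to approximate lattices with the popular difference argument of Tao \cite{Tao}, which is also the starting point of \cite{Mac1}. The Palm measure of $YY'^{-1}$ is closely related to the intersection spaces of Bj\"orklund, Hartnick and Karasik \cite{BHK}, and its total mass to the intersection covolume of Avraham-Re'em, Bj\"orklund and Cullman \cite{ABC}. The example is built in Section \ref{Section: example}.

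\section{Preliminaries}

\subsection{Notation}
Unless otherwise stated, $G$ is a simple group. It is unimodular, compactly generated and open in $\mathbb{G}(k)$ \cite[Ch.~I]{Mar}. We write $m$ for a Haar measure and $\mathfrak{g}$ for the Lie algebra, on which $G$ acts strongly irreducibly. By the Howe--Moore theorem \cite{HM}, every ergodic probability measure preserving action of $G$ is mixing.

Embed $\mathbb{G}$ in some $\SL_N$, fix an operator norm on $N\times N$ matrices, and set
$$|g|:=\log(1+\|g-1\|)+\log(1+\|g^{-1}-1\|).$$
This is a symmetric, subadditive and proper function, so $d(x,y):=|x^{-1}y|$ is a left-invariant metric. It satisfies
\begin{equation}\label{Eq: conjugation}
|hgh^{-1}|\leq\|h\|\|h^{-1}\|\,|g|.
\end{equation}
Write $V_r:=\{g:|g|<r\}$. Then $m(V_{2r})=O(m(V_r))$ for $r\leq1$. Fix $r_*\in(0,1)$ so small that the logarithm series is a bi-Lipschitz map from $V_{7r_*}$ into $\mathfrak{g}$. A set is \emph{$r$-separated} if its points are at mutual distance at least $r$, and $N_r(A)$ is the largest size of an $r$-separated subset of $A$. A set is \emph{locally finite} if it meets compact sets in finite sets.

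\subsection{Random sets}
The closed subsets of $G$ form a compact metrizable space $\mathcal{C}(G)$ for the Chabauty topology. We will use the following property: if $Y_j\to Y$, then every point of $Y$ is a limit of points of $Y_j$. It implies that the maps $Y\mapsto\overline{Y^{-1}Y}$ and $(Y,Y')\mapsto\overline{YY'^{-1}}$ are Borel. The first map is $G$-invariant. Hence, for an ergodic invariant random set, $\overline{Y^{-1}Y}$ is almost surely constant.

\begin{lemma}\label{Lemma: intensity}
Let $Z$ be a countable union of random locally finite subsets of a unimodular group. Suppose that the measure $M(A):=\mathbf{E}|Z\cap A|$ is left-invariant. Then there is $\iota(Z)\in[0,\infty]$ such that $M(A)=\iota(Z)m(A)$ whenever $0<m(A)<\infty$. In particular, $\iota(Zh)=\iota(Z)$ for every group element $h$.
\end{lemma}

\begin{proof}
The measure $M$ is a countable sum of finite measures, so Tonelli's theorem applies to it. Integrate $\mathbf{1}_{A'}(g^{-1}x)\mathbf{1}_A(x)$ against $dm(g)\,dM(x)$ in both orders. This gives $m(A')M(A)=m(A)M(A')$.
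\end{proof}

\subsection{Conjugating small elements}
Fix a non-zero nilpotent element $E\in\mathfrak{g}$, and put $n_t:=\exp(tE)$ for $t\in k$. Let $s$ be the largest integer with $\ad_E^s\neq0$, and let $Q:=\ad_E^s/s!$. By the Jacobson--Morozov theorem, $Q(\mathfrak{g})$ is the top weight space of an $\mathfrak{sl}_2$-triple. It is therefore an abelian subalgebra of nilpotent matrices, and $\exp:Q(\mathfrak{g})\to G$ is a proper homomorphism.

\begin{lemma}\label{Lemma: shearing}
Let $\delta_j\to e$ in $G$ and $T_j\to\infty$ in $k$. Suppose that $T_j^s\log\delta_j\to W\in\mathfrak{g}$. Then
$$n_{\tau T_j}\,\delta_j\,n_{\tau T_j}^{-1}\longrightarrow\exp(\tau^sQW),$$
uniformly for $\tau$ in compact subsets of $k$.
\end{lemma}

\begin{proof}
The matrices
$$A_j:=\Ad(n_{\tau T_j})\log\delta_j=\sum_{i\leq s}\frac{(\tau T_j)^i}{i!}\ad_E^i\log\delta_j$$
converge uniformly to the nilpotent matrix $\tau^sQW$. Thus they are bounded and $A_j^N\to0$. So, over any $k$, we may pass to the limit in the exponential series.
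\end{proof}

Fix also a symmetric probability measure $\mu$ on $G$, with a continuous compactly supported density $\phi$ whose support generates $G$. Set
$$\mu_n:=\frac1n\sum_{j=n+1}^{2n}\mu^{*j}.$$
By \eqref{Eq: conjugation} there is $M>0$ such that
\begin{equation}\label{Eq: distortion}
|hgh^{-1}|\leq e^{Mn}|g|\quad\text{for all } g\in G,\ h\in\supp\mu_n.
\end{equation}
The next estimate is a form of the contraction inequality of Eskin and Margulis \cite{EM}.

\begin{lemma}\label{Lemma: expansion}
There is $\theta>0$ such that, uniformly for $w\in V_{r_*}\setminus\{e\}$,
$$\mu_n\{h:|hwh^{-1}|\leq6|w|\}=O(e^{-\theta n}).$$
\end{lemma}

\begin{proof}
The group $\Ad(G)$ is unbounded, strongly irreducible and of determinant one. By Furstenberg's theorem (see \cite[Ch.~4]{BQ} for local fields), the top Lyapunov exponent of $\mu$ on $\mathfrak{g}$ is positive. It is the limit of $\frac1n\int\log\|\Ad(h)W\|\,d\mu^{*n}(h)$, uniformly over unit vectors $W$. Choose $n_1$ such that $\int\log(\|\Ad(h)W\|/\|W\|)\,d\mu^{*n_1}(h)\geq1$ for all $W\neq0$. The integrand is bounded. So for $\alpha>0$ small enough,
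$$\int\|\Ad(h)W\|^{-\alpha}\,d\mu^{*n_1}(h)\leq(1-\alpha/2)\|W\|^{-\alpha}.$$
Iterate this and apply Markov's inequality. For each fixed $A$, the $\mu_n$-probability that $\|\Ad(h)W\|\leq A\|W\|$ is then exponentially small, uniformly in $W$. It remains to take $W=\log w$.
\end{proof}

\subsection{Two ergodic theorems}
Let $\nu$ be an ergodic invariant probability measure on $\mathcal{C}(G)$, and let $\mathcal{A}\subset\mathcal{C}(G)$ be Borel. Fix $\lambda\in k$ with $|\lambda|>1$.

If $J\subset k$ is a closed ball of positive radius, then $(\lambda^aJ)_{a\geq0}$ is a tempered F\o lner sequence in $k$. The flow $(n_t)$ is ergodic, by mixing. So the pointwise ergodic theorem \cite{Lin} gives
\begin{equation}\label{Eq: Birkhoff}
\frac{1}{\mathrm{vol}(\lambda^aJ)}\int_{\lambda^aJ}\mathbf{1}_{\mathcal{A}}(n_tY)\,dt\underset{a\to\infty}{\longrightarrow}\nu(\mathcal{A})\quad\text{for $\nu$-almost every }Y.
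\end{equation}

\begin{lemma}\label{Lemma: random ergodic}
For all $Y$ in a $G$-invariant conull set, $\mu_n\{h:hgY\in\mathcal{A}\}$ is a continuous function of $g\in G$. It tends to $\nu(\mathcal{A})$ as $n\to\infty$, uniformly on compact sets.
\end{lemma}

\begin{proof}
Put $F_n(Y):=\frac1n\sum_{j=n}^{2n-1}\mu^{*j}\{h:hY\in\mathcal{A}\}$. By the ergodic theorem for Markov operators \cite[VIII.6]{DS}, $F_n\to\nu(\mathcal{A})$ almost everywhere. The set of $Y$ such that $F_n(xY)\to\nu(\mathcal{A})$ for almost every $x\in G$ is invariant and conull. Now
$$\mu_n\{h:hgY\in\mathcal{A}\}=\int_GF_n(xY)\phi(xg^{-1})\,dm(x),$$
and we conclude by dominated convergence.
\end{proof}

\section{Holes force dimension zero}\label{Section: dimension}

In this section and the next, $Y$ and $Y'$ are independent ergodic invariant random sets, with laws $\nu$ and $\nu'$. We write
$$C(Y,Y'):=\overline{YY'^{-1}},\qquad\text{so that}\qquad C(gY,hY')=g\,C(Y,Y')\,h^{-1}.$$

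\begin{proposition}\label{Proposition: dimension zero}
Suppose that $YY'^{-1}Y'$ is not almost surely dense. Then there are Borel sets $\mathcal{G},\mathcal{G}'\subset\mathcal{C}(G)$, with $\nu(\mathcal{G})>9/10$ and $\nu'(\mathcal{G}')>9/10$, such that for every $\kappa>0$,
$$N_r\big(C(Y,Y')\cap V_3\big)=O_\kappa(r^{-\kappa})$$
uniformly for $r\leq1$ and $(Y,Y')\in\mathcal{G}\times\mathcal{G}'$.
\end{proposition}

\subsection{Holes and independent translates}
Let $D$ be the almost sure value of $\overline{Y'^{-1}Y'}$. By assumption, $YD$ misses some fixed ball with positive probability. By invariance we may centre this ball at $e$. So there is $\rho>0$ such that
$$\mathcal{H}:=\{Y:YD\cap V_{2\rho}=\emptyset\}$$
has measure $\beta:=\nu(\mathcal{H})>0$. For a tuple $u=(u_1,\ldots,u_l)\in G^l$, put
$$\mathcal{B}(u):=\{Y':u_iY'\cap V_\rho=\emptyset\text{ for all }i\}.$$

\begin{lemma}\label{Lemma: holes}
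Suppose that $Y\in\mathcal{H}$, that $Y'^{-1}Y'\subset D$, and that $C(Y,Y')$ meets $V_\rho u_i$ for every $i$. Then $Y'\in\mathcal{B}(u)$.
\end{lemma}

\begin{proof}
Take $c\in C(Y,Y')\cap V_\rho u_i$. If $u_iy'\in V_\rho$ for some $y'\in Y'$, then $cy'\in V_{2\rho}$. But $cy'\in\overline{YY'^{-1}y'}\subset\overline{YD}$, and this set misses the open set $V_{2\rho}$.
\end{proof}

\begin{lemma}\label{Lemma: spread}
There are $l\in\mathbb{N}$ and $L>0$ such that $\nu'(\mathcal{B}(u))<\beta$ whenever $u\in G^l$ satisfies $|u_iu_{i'}^{-1}|>L$ for all $i\neq i'$.
\end{lemma}

We call such a tuple \emph{spread}. This is an open condition.

\begin{proof}
Let $f$ be the indicator of $\{Y':Y'\cap V_\rho\neq\emptyset\}$, and let $p:=\int f\,d\nu'$. Then $p>0$, because $Y'$ is non-empty and $\nu'$ is invariant. Choose $l>2/(p\beta)$. By mixing, for $L$ large the covariance of $f(u_iY')$ and $f(u_{i'}Y')$ is at most $\beta p^2/2$ when $i\neq i'$. The sum $\sum_if(u_iY')$ has mean $lp$ and vanishes on $\mathcal{B}(u)$. Chebyshev's inequality gives
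$$\nu'(\mathcal{B}(u))\leq\frac{lp+l^2\beta p^2/2}{l^2p^2}<\beta.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{Proposition: dimension zero}}
Fix a countable dense set $\mathcal{U}\subset G^l$. Fix also a countable family $\mathcal{J}$ of closed balls that contains a neighbourhood basis of each point of $k$. By Egorov's theorem there are Borel sets $\mathcal{E}$ and $\mathcal{E}'$, of measure as close to $1$ as we wish, with the following properties:
\begin{itemize}
\item for each $J\in\mathcal{J}$, the convergence \eqref{Eq: Birkhoff} for $\nu$ and $\mathcal{H}$ is uniform on $\mathcal{E}$;
\item for each $J\in\mathcal{J}$ and $u\in\mathcal{U}$, the convergence \eqref{Eq: Birkhoff} for $\nu'$ and $\mathcal{B}(u)$ is uniform on $\mathcal{E}'$;
\item $Y'^{-1}Y'\subset D$ for all $Y'\in\mathcal{E}'$.
\end{itemize}
Define
$$\mathcal{G}:=\big\{Y:m\{g\in V_4:gY\notin\mathcal{E}\}<m(V_1)/4\big\},$$
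and define $\mathcal{G}'$ from $\mathcal{E}'$ in the same way. By Fubini's theorem and Markov's inequality, we can arrange that both sets have measure greater than $9/10$.

\begin{lemma}\label{Lemma: no rich cluster}
For every $\sigma\in(0,1)$ there is $r_0>0$ with the following property. If $r<r_0$, $c\in V_3$ and $(Y,Y')\in\mathcal{G}\times\mathcal{G}'$, then $N_{\sigma r}\big(C(Y,Y')\cap cV_r\big)<l$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $r_j\to0$, $c_j\in V_3$, $(Y_j,Y_j')\in\mathcal{G}\times\mathcal{G}'$, and $\sigma r_j$-separated elements $\delta_{j,1},\ldots,\delta_{j,l}\in V_{r_j}$, such that $c_j\delta_{j,i}\in C(Y_j,Y_j')$. Choose integers $a_j\to\infty$ with $1\leq|\lambda|^{sa_j}r_j\leq|\lambda|^s$. Along a subsequence,
$$\lambda^{sa_j}\log\delta_{j,i}\longrightarrow W_i,$$
and $W_1,\ldots,W_l\in\mathfrak{g}$ are pairwise distinct.

We first move to a generic position. For $i\neq i'$, the regular map $g\mapsto Q\Ad(g)(W_i-W_{i'})$ is not identically zero, by irreducibility. Its zero set is thus Haar-null. So there is a compact set $K_0\subset V_1$, with $m(K_0)>m(V_1)/2$, on which none of these maps vanishes. By the definition of $\mathcal{G}$ and $\mathcal{G}'$, and by unimodularity, we can pick $g_j\in K_0$ such that
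$$\widetilde{Y}_j:=g_jc_j^{-1}Y_j\in\mathcal{E},\qquad\widetilde{Y}_j':=g_jY_j'\in\mathcal{E}'.$$
We may assume that $g_j\to g\in K_0$. Then $g_j\delta_{j,i}g_j^{-1}\in C(\widetilde{Y}_j,\widetilde{Y}_j')$, and the vectors $v_i:=Q\Ad(g)W_i$ are pairwise distinct.

If $\tau_0\in k$ is large enough, the tuple $(\exp(\tau_0^sv_i))_{i}$ is spread. Hence there are a spread tuple $u\in\mathcal{U}$ and a ball $J\in\mathcal{J}$ around $\tau_0$ such that $\exp(\tau^sv_i)\in V_\rho u_i$ for all $\tau\in J$ and all $i$. By Lemma \ref{Lemma: shearing}, for $j$ large and all $t\in\lambda^{a_j}J$,
$$n_tg_j\delta_{j,i}g_j^{-1}n_t^{-1}\in V_\rho u_i\cap C(n_t\widetilde{Y}_j,n_t\widetilde{Y}_j')\qquad(1\leq i\leq l).$$
Lemma \ref{Lemma: holes} now gives
$$\mathbf{1}_{\mathcal{H}}(n_t\widetilde{Y}_j)\leq\mathbf{1}_{\mathcal{B}(u)}(n_t\widetilde{Y}_j')\quad\text{for all }t\in\lambda^{a_j}J.$$
Average over $t$ and let $j\to\infty$. The ergodic averages converge uniformly on $\mathcal{E}$ and $\mathcal{E}'$, so $\beta\leq\nu'(\mathcal{B}(u))$. This contradicts Lemma \ref{Lemma: spread}.
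\end{proof}

Let $(Y,Y')\in\mathcal{G}\times\mathcal{G}'$ and $A:=C(Y,Y')\cap V_3$. The open balls of radius $r$ around a maximal $r$-separated subset of $A$ cover $A$. So Lemma \ref{Lemma: no rich cluster} gives $N_{\sigma r}(A)\leq l\,N_r(A)$ for all $r<r_0$. By iteration, $N_r(A)=O_\sigma(r^{-\kappa})$ with $\kappa=\log l/\log(1/\sigma)$. As $l$ does not depend on $\sigma$, the exponent $\kappa$ is arbitrarily small. This proves Proposition \ref{Proposition: dimension zero}.\qed

\section{Counting close pairs}\label{Section: pairs}

We now prove Theorem \ref{Theorem: two sets}. Assume that $YY'^{-1}Y'$ is not almost surely dense, and let $\mathcal{G},\mathcal{G}'$ be given by Proposition \ref{Proposition: dimension zero}. We abbreviate $C(Y,Y')$ to $C$, and write $\mathbf{P}:=\nu\otimes\nu'$. The points where $C$ splits at scale $r$ form the closed set
$$C_r:=\{c\in C:\text{ there is }c'\in C\text{ with }r\leq d(c,c')\leq2r\}.$$

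\subsection{Close pairs are rare}
For small $r$, let $n(r):=\lfloor\log(1/r)/2M\rfloor$, with $M$ as in \eqref{Eq: distortion}. Let $\mathcal{S}_r$ be the set of pairs $(Y,Y')$ such that
$$C_r\cap V_r\neq\emptyset\qquad\text{and}\qquad\mu_{n(r)}\{h:(hY,hY')\in\mathcal{G}\times\mathcal{G}'\}\geq3/5.$$

\begin{proposition}\label{Proposition: close pairs}
There is $\theta'>0$ such that $\mathbf{P}(\mathcal{S}_r)=O\big(r^{\theta'}m(V_r)\big)$ as $r\to0$.
\end{proposition}

\begin{proof}
Write $n=n(r)$, so that $e^{Mn}\leq r^{-1/2}$. We take $r$ small enough that $3r^{1/2}<r_*$. For $h\in\supp\mu_n$, let $\mathcal{T}_h$ be the set of pairs $(Y,Y')\in\mathcal{G}\times\mathcal{G}'$ for which there are $x,x'\in C(Y,Y')$ with
\begin{equation}\label{Eq: witnesses}
|h^{-1}xh|<r,\qquad|h^{-1}x^{-1}x'h|\leq2r,\qquad|x^{-1}x'|\geq r.
\end{equation}
We will estimate $\int\mathbf{P}(\mathcal{T}_h)\,d\mu_n(h)$ in two ways.

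\smallskip
\emph{Lower bound.} Let $(Y,Y')\in\mathcal{S}_r$. Take $c\in C\cap V_r$ and $c'\in C$ with $r\leq|c^{-1}c'|\leq2r$. By Lemma \ref{Lemma: expansion}, we have $|hc^{-1}c'h^{-1}|\geq r$ outside a set of $h$ of $\mu_n$-measure $O(e^{-\theta n})$. So, if $r$ is small, the points $x=hch^{-1}$ and $x'=hc'h^{-1}$ show that $(hY,hY')\in\mathcal{T}_h$ with $\mu_n$-probability at least $1/2$. As $\mathbf{P}$ is invariant under the diagonal action,
\begin{equation}\label{Eq: lower}
\mathbf{P}(\mathcal{S}_r)\leq2\int\mathbf{P}(\mathcal{T}_h)\,d\mu_n(h).
\end{equation}

\smallskip
\emph{Upper bound.} Now we use the invariance of $\nu$ alone. It gives
\begin{equation}\label{Eq: unfolding}
m(V_1)\int\mathbf{P}(\mathcal{T}_h)\,d\mu_n(h)=\mathbf{E}\int m\{g\in V_1:(g^{-1}Y,Y')\in\mathcal{T}_h\}\,d\mu_n(h).
\end{equation}
Fix $(Y,Y')$. The inner integral vanishes unless $(g_0^{-1}Y,Y')\in\mathcal{G}\times\mathcal{G}'$ for some $g_0\in V_1$, so we assume that this holds. Put $\epsilon:=r^{3/2}/4$, and let $\mathcal{N}$ be a maximal $\epsilon$-separated subset of $C\cap V_2$. Since $g_0^{-1}(C\cap V_2)\subset C(g_0^{-1}Y,Y')\cap V_3$, Proposition \ref{Proposition: dimension zero} gives
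$$|\mathcal{N}|=O_\kappa(r^{-3\kappa/2}).$$

Suppose that $g\in V_1$ and $(g^{-1}Y,Y')\in\mathcal{T}_h$. Let $x,x'\in g^{-1}C$ satisfy \eqref{Eq: witnesses}. By \eqref{Eq: distortion}, $|x|$ and $|x'|$ are at most $3r^{1/2}<1$. Hence $gx$ and $gx'$ lie in $C\cap V_2$, and there are $v,v'\in V_\epsilon$ such that
$$z:=gxv\in\mathcal{N},\qquad z':=gx'v'\in\mathcal{N}.$$
By \eqref{Eq: distortion} again, $|h^{-1}vh|$ and $|h^{-1}v'h|$ are at most $r/4$. This has two consequences. First, $h^{-1}g^{-1}zh\in V_{2r}$, that is,
\begin{equation}\label{Eq: g}
g\in z\,hV_{2r}h^{-1}.
\end{equation}
Secondly, the element $w:=z^{-1}z'=v^{-1}x^{-1}x'v'$ satisfies
\begin{equation}\label{Eq: h}
r/2\leq|w|\leq3r^{1/2},\qquad|h^{-1}wh|\leq3r\leq6|w|.
\end{equation}

For a given pair $(z,z')\in\mathcal{N}^2$, the set of $h$ satisfying \eqref{Eq: h} has $\mu_n$-measure $O(e^{-\theta n})$, by Lemma \ref{Lemma: expansion} and the symmetry of $\mu_n$. For given $z$ and $h$, the set of $g$ satisfying \eqref{Eq: g} has measure $m(V_{2r})$, by unimodularity. The inner integral in \eqref{Eq: unfolding} is therefore
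$$O\big(|\mathcal{N}|^2e^{-\theta n}m(V_{2r})\big)=O_\kappa\big(r^{\theta/2M-3\kappa}m(V_r)\big),$$
uniformly in $(Y,Y')$. Take $\kappa=\theta/12M$ and combine this with \eqref{Eq: lower}.
\end{proof}

\subsection{Summing over scales}
Fix $n_0\in\mathbb{N}$. For $R>0$, define the Borel sets
\begin{align*}
\mathcal{A}_R&:=\{Y:\mu_n\{h:hgY\in\mathcal{G}\}\geq4/5\text{ for all }n\geq n_0,\ g\in V_R\},\\
\mathcal{A}'&:=\{Y':\mu_n\{h:hY'\in\mathcal{G}'\}\geq4/5\text{ for all }n\geq n_0\}.
\end{align*}
By Lemma \ref{Lemma: random ergodic}, their measures tend to $1$ as $n_0\to\infty$.

\begin{lemma}\label{Lemma: restricted intensity}
For every $n_0$, we have $\mathbf{E}\big[|C\cap V_1|\,\mathbf{1}_{\mathcal{A}_2\times\mathcal{A}'}\big]<\infty$.
\end{lemma}

\begin{proof}
Put $r_j:=2^{-j}$. Fix $j_0$ so large that $n(r_j)\geq n_0$, and that Proposition \ref{Proposition: close pairs} applies to $r_j$, for all $j\geq j_0$. Choose maximal $r_j$-separated subsets $P_j\subset C\cap V_1$ with $P_{j_0}\subset P_{j_0+1}\subset\cdots$. Their union is dense in $C\cap V_1$, so $|C\cap V_1|=\sup_j|P_j|$.

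A point $c\in P_j\setminus P_{j-1}$ is at distance less than $2r_j$ from a point of $P_{j-1}$, and at distance at least $r_j$ from it. So $c\in C_{r_j}$. The balls $cV_{r_j/2}$ around these points are disjoint, whence
$$|C\cap V_1|\leq N_{r_{j_0}}(V_1)+\sum_{j>j_0}\frac{m(C_{r_j}V_{r_j}\cap V_2)}{m(V_{r_j/2})}.$$
If $(Y,Y')\in\mathcal{A}_2\times\mathcal{A}'$ and $g\in C_{r_j}V_{r_j}\cap V_2$, then $(g^{-1}Y,Y')\in\mathcal{S}_{r_j}$. By the invariance of $\nu$, the integral of the $j$-th term over $\mathcal{A}_2\times\mathcal{A}'$ is at most
$$\frac{m(V_2)\,\mathbf{P}(\mathcal{S}_{r_j})}{m(V_{r_j/2})}=O(2^{-\theta'j}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: two sets}]
Letting $n_0\to\infty$ in Lemma \ref{Lemma: restricted intensity}, we see that $C\cap V_1$ is almost surely finite. By invariance, $C$ is almost surely locally finite, and so it equals $YY'^{-1}$. We can therefore define its Palm measure. For a Borel set $\mathcal{S}\subset\mathcal{C}(G)^2$, put
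$$\Pi(\mathcal{S}):=\iota\big(\{c\in C:(c^{-1}Y,Y')\in\mathcal{S}\}\big).$$
This is a countable sum of finite measures, and its total mass is $\iota(C)$.

Replacing $Y'$ by $hY'$ does not change $\mathbf{P}$. It turns the random set in the definition of $\Pi(\mathcal{S})$ into $\{c\in C:(hc^{-1}Y,hY')\in\mathcal{S}\}h^{-1}$. By Lemma \ref{Lemma: intensity}, $\Pi$ is thus invariant under the diagonal action of $G$.

Choose $n_0$ such that $\nu(\mathcal{A}_3)>3/4$ and $\nu'(\mathcal{A}')>3/4$, and let $\mathcal{S}:=\mathcal{A}_3\times\mathcal{A}'$. If $c\in V_1$ and $c^{-1}Y\in\mathcal{A}_3$, then $Y\in\mathcal{A}_2$. So $\Pi(\mathcal{S})<\infty$ by Lemma \ref{Lemma: restricted intensity}.

The measure $\Pi$ is carried by any product of two $G$-invariant conull sets. Hence Lemma \ref{Lemma: random ergodic}, applied to $\mathcal{A}_3$ and to $\mathcal{A}'$, shows that
$$\liminf_{n}\mu_n\{h:(hY,hY')\in\mathcal{S}\}\geq1/2\quad\text{for $\Pi$-almost every }(Y,Y').$$
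By Fatou's lemma and the invariance of $\Pi$,
$$\tfrac12\,\iota(C)\leq\liminf_n\int\Pi(h^{-1}\mathcal{S})\,d\mu_n(h)=\Pi(\mathcal{S})<\infty.\qedhere$$
\end{proof}

\section{From finite intensity to approximate lattices}\label{Section: structure}

The next proposition does not use simplicity.

\begin{proposition}\label{Proposition: structure}
Let $G$ be a unimodular second countable locally compact group. Let $Y$ be an ergodic invariant random set with law $\nu$, and let $Y'$ be an independent copy. Suppose that $YY'^{-1}$ has finite intensity, and put $K:=\iota(YY'^{-1})/\iota(Y)$. Then
$$\Lambda:=\{x\in G:x\in Y^{-1}Y\text{ almost surely}\}$$
is an approximate lattice, and every element of $\supp\nu$ is covered by at most $2K$ left translates of $\Lambda$.
\end{proposition}

\subsection{Popular differences}
For fixed $Y'$, the set $YY'^{-1}$ contains a right translate of $Y$. So $Y$ is locally finite and $0<\iota(Y)<\infty$. We normalise $m$ so that $\iota(Y)=1$.

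For $x\in G$ let $B_x:=\{X\in\mathcal{C}(G):x\in X\}$, and for a countable set $Z\subset G$ let $B_Z:=\bigcup_{x\in Z}B_x$. If $\mathcal{S}$ is a Borel subset of some $B_Z$, then $\{g:g^{-1}Y\in\mathcal{S}\}$ is contained in $YZ^{-1}$. We may thus define
$$\eta(\mathcal{S}):=\iota\big(\{g\in G:g^{-1}Y\in\mathcal{S}\}\big).$$
This is a $\sigma$-finite measure on each $B_Z$. It is $G$-invariant by Lemma \ref{Lemma: intensity}, and it vanishes on $G$-invariant $\nu$-null sets. Moreover,
$$\eta(B_x)=1,\qquad\eta(B_Z)=\iota(YZ^{-1}).$$
The function $X\mapsto\eta(B_X)$, defined on locally finite sets, is $G$-invariant and has $\nu$-integral $K$. By ergodicity,
\begin{equation}\label{Eq: K}
\eta(B_X)=K\quad\text{for $\nu$-almost every $X$ and for $\eta$-almost every $X$.}
\end{equation}

For $0<\epsilon\leq1$, the set of \emph{$\epsilon$-popular differences} is
$$S_\epsilon:=\{x\in G:\eta(B_e\cap B_x)\geq\epsilon\}.$$
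It is symmetric and contains $e$. Note that $\eta(B_e\cap B_x)$ is the intensity of $Y\cap Yx^{-1}$, and that the event $x\in Y^{-1}Y$ is invariant. So $\Lambda=\bigcup_{\epsilon>0}S_\epsilon$, and each $x\notin\Lambda$ is almost surely not in $Y^{-1}Y$.

\begin{lemma}\label{Lemma: popular}
Let $Z\subset G$ be countable and non-empty.
\begin{enumerate}
\item The set $S_\epsilon$ is locally finite.
\item If $\eta(B_Z)\leq A$, then among any $n>2A$ elements $x_1,\ldots,x_n$ of $Z$ there are two with $x_i^{-1}x_j\in S_{1/2A}$. Hence $Z\subset FS_{1/2A}$ with $|F|\leq2A$.
\item We have $\eta(B_{ZS_\epsilon})\leq K\epsilon^{-1}\eta(B_Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The measure $\eta$ on $B_e$ is a probability measure carried by locally finite sets. If a compact set contained infinitely many $x_i\in S_\epsilon$, then the sets $X\in B_e$ containing infinitely many of them would have measure at least $\epsilon$.

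(2) Suppose that $x_i^{-1}x_j\notin S_{1/2A}$ for all $i\neq j$. The Cauchy--Schwarz inequality applied to $\sum_i\mathbf{1}_{B_{x_i}}$ gives $n^2\leq A(n+n^2/2A)$, so $n\leq2A$. For the last assertion, take for $F$ a maximal family of this kind.

(3) Consider the pairs $(X,X')\in B_{ZS_\epsilon}\times B_Z$ with $X\cap X'\neq\emptyset$. By \eqref{Eq: K}, their $\eta\otimes\eta$-measure is at most $K\eta(B_Z)$. On the other hand, suppose that $X$ contains $zx$ with $z\in Z$ and $x\in S_\epsilon$. Then $X$ meets every $X'\in B_z\cap B_{zx}$, and these form a set of measure at least $\epsilon$. So the measure of the set of pairs is at least $\epsilon\,\eta(B_{ZS_\epsilon})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Proposition: structure}]
Put $S:=S_{1/2K}$, a closed set. By \eqref{Eq: K} and Lemma \ref{Lemma: popular}(2), almost every $X$ has the following property: among any $\lfloor2K\rfloor+1$ points of $X$, two satisfy $x_i^{-1}x_j\in S$. This is a closed condition in the Chabauty topology. So it holds on $\supp\nu$, and every $X\in\supp\nu$ is covered by at most $2K$ left translates of $S\subset\Lambda$.

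The set $\Lambda$ is countable, so we can fix $X\in\supp\nu$ with $\Lambda\subset X^{-1}X$. Write $X\subset FS$ with $F$ finite. Then $\Lambda\subset SF^{-1}FS$, and therefore
$$\Lambda\subset SF_0S,\qquad\text{where }F_0:=F^{-1}F\cap S\Lambda S.$$
As $F_0$ is finite, $F_0\subset S_\epsilon^3$ for some $\epsilon\leq1/2K$. Thus $\Lambda\subset S_\epsilon^5$. By Lemma \ref{Lemma: popular}(3), $\eta(B_{\Lambda^2})\leq(K/\epsilon)^{10}$. By Lemma \ref{Lemma: popular}(2), $\Lambda^2\subset F_1S_{\epsilon'}$ for a finite set $F_1$ and some $\epsilon'>0$. This shows both that $\Lambda$ is an approximate subgroup and that $\Lambda^2$ is locally finite. In particular, $\Lambda$ is uniformly discrete.

For the co-volume we use a standard greedy construction, as in \cite{Hru,Mac1}. Take an open neighbourhood $W$ of $e$ with $WW^{-1}\cap\Lambda^2=\{e\}$, and write $G=\bigcup_{i\geq1}Wg_i$. Define
$$\mathcal{F}_i:=Wg_i\setminus\bigcup_{j<i}\Lambda^2\mathcal{F}_j,\qquad\mathcal{F}:=\bigcup_i\mathcal{F}_i.$$
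Then $\Lambda^2\mathcal{F}=G$ and $\mathcal{F}\mathcal{F}^{-1}\cap\Lambda^2=\{e\}$. By the second property, a left translate of $\Lambda$ meets $\mathcal{F}^{-1}$ in at most one point. So $m(\mathcal{F})=\mathbf{E}|Y\cap\mathcal{F}^{-1}|\leq2K$. Finally, $\Lambda^2\subset\Lambda F_1^{-1}$ by symmetry, and hence $G=\Lambda F_1^{-1}\mathcal{F}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{Theorem: main}]
Let $Y'$ be an independent copy of $Y$, and let $D$ be the almost sure value of $\overline{Y^{-1}Y}$. Almost surely, $YY^{-1}Y$ and $YY'^{-1}Y'$ both have closure $\overline{YD}$. So if (1) fails, Theorem \ref{Theorem: two sets} shows that $YY'^{-1}$ has finite intensity. Proposition \ref{Proposition: structure} then gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: hull}]
Every $Y\in\Omega_X$ satisfies $Y^{-1}Y\subset\overline{X^{-1}X}$. So for $y\in Y$, the set $y^{-1}YY^{-1}Y$ lies in the closure of $(X^{-1}X)^2$ and is not dense. Thus conclusion (2) of Theorem \ref{Theorem: main} holds.

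Suppose now that $X\in\supp\nu$ and that $X^{-1}X$ is locally finite, hence closed and countable. Each element of $X^{-1}X\setminus\Lambda$ is almost surely not in $Y^{-1}Y$. So $Y^{-1}Y=\Lambda$ almost surely, and $\Lambda\subset X^{-1}X$. The closed condition $Y^{-1}Y\subset\Lambda$ passes to $\supp\nu$, whence $X^{-1}X=\Lambda$.
\end{proof}

\begin{remark}\label{Remark: comparison}
Suppose, as in \cite[Thm.~1.3]{Mac1}, that $X^{-1}X$ and $XX^{-1}$ are uniformly discrete. Then Theorem \ref{Theorem: hull} applies. Moreover the sets $YX^{-1}$, for $Y\in\Omega_X$, are uniformly discrete with a common constant, so $\eta(B_X)<\infty$. By Lemma \ref{Lemma: popular}(2), $X\subset F\Lambda$ with $F$ finite, whether or not $X\in\supp\nu$. We thus recover that theorem for $\mathbb{G}(k)^+$, in every rank and without superrigidity.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Theorem: return times}]
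Let $Y_z$ be the closure of $T(z,B)^{-1}$. For $O\subset G$ open, the set $\{z:Y_z\cap O\neq\emptyset\}=OB$ is analytic, so $z\mapsto Y_z$ is measurable. This map is equivariant, and $Y_z$ is almost surely non-empty. Hence $Y_z$ is an ergodic invariant random set. We have $Y_z^{-1}Y_z\subset\overline{\mathcal{R}(B)}$. If $\mathcal{R}(B)^2$ is not dense, it follows as above that $Y_zY_z^{-1}Y_z$ is not dense. By Theorem \ref{Theorem: main}, almost surely $Y_z\subset F\Lambda$ with $F$ finite, and then $T(z,B)\subset\Lambda F^{-1}$.
\end{proof}

\section{Two factors are not enough}\label{Section: example}

\begin{proof}[Proof of Proposition \ref{Proposition: example}]
Let $G=\SL_2(\mathbb{R})$, and consider on $\mathbb{Z}^4$ the quadratic form
$$q(a,b,c,d):=a^2+b^2-3c^2-21d^2.$$
Working modulo $3$ and $9$, one sees that $q$ is anisotropic over $\mathbb{Q}$. It has signature $(2,2)$, so we may identify $(\mathbb{R}^4,q)$ with the space of real $2\times2$ matrices equipped with the determinant. The action $(g_1,g_2)\cdot x=g_1xg_2^{-1}$ makes $G\times G$ a double cover of $\SO(q,\mathbb{R})^\circ$.

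Let $\Gamma\subset G\times G$ be the stabiliser of $\mathbb{Z}^4$. As $q$ is anisotropic, $\Gamma$ is a co-compact lattice \cite{BHC}. The discriminant $63$ of $q$ is not a square, so $\SO(q)$ is almost $\mathbb{Q}$-simple and $\Gamma$ projects densely to each factor. Consequently the first factor acts minimally and ergodically on $(G\times G)/\Gamma$.

Define
$$X:=\{x\in\mathbb{Z}^4:q(x)=1\}\subset G.$$
This set is infinite and $\Gamma$-invariant. The map $(g_1,g_2)\Gamma\mapsto g_1Xg_2^{-1}$ is continuous and equivariant for the first factor. By minimality its image is $\Omega_X$. So $\Omega_X$ is minimal and carries an ergodic invariant probability measure. It does not contain the empty set, so $X$ is relatively dense. For distinct $x,y\in X$,
$$\tr(x^{-1}y)=\tr(xy^{-1})=2-q(x-y)\in\mathbb{Z}\setminus\{2\}.$$
This proves (1), and shows that $X$ is uniformly discrete.

Suppose that some element of $\Omega_X$ is covered by $n$ left translates of an approximate lattice $\Lambda$. Then among any $n+1$ of its points, two satisfy $y_i^{-1}y_j\in\Lambda^2$. Since $\Lambda^2$ is locally finite, this is a closed invariant condition. By minimality it holds for $Xg^{-1}$, for every $g\in G$. Choose $x_0,\ldots,x_n\in X$ pairwise distinct modulo $\pm1$. For every $g\in G$ there are then $i\neq j$ with $gx_i^{-1}x_jg^{-1}\in\Lambda^2$. So $G$ is a countable union of cosets of centralisers of non-central elements. These cosets are Haar-null, a contradiction.
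\end{proof}

\end{document}
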